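\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\CC}{\mathcal C}
\newcommand{\CN}{\mathcal N}
\newcommand{\CP}{\mathcal P}
\newcommand{\La}{\Lambda}
\newcommand{\Leb}{\operatorname{Leb}}

\begin{document}
\title[SRB measures away from sinks]{SRB measures for attractors away from sinks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for almost every smooth vector field on a closed manifold of any dimension, every attractor carries an ergodic SRB measure, unless arbitrarily small $C^1$ perturbations create a sink next to it. Singularities and homoclinic tangencies are allowed, and nothing is assumed about invariant splittings or Lyapunov exponents. It follows that smooth systems with a sink or an SRB measure are $C^1$-dense, both among vector fields and among diffeomorphisms.
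\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

The purpose of this paper is to construct SRB measures on attractors for which no form of hyperbolicity is assumed.

These measures were discovered on uniformly hyperbolic attractors (see the survey \cite{You}). For flows with singularities, they were constructed on singular hyperbolic attractors by Ara\'ujo, Pacifico, Pujals and Viana \cite{APPV} in dimension three, and by Leplaideur and Yang \cite{LY} in any dimension. Behind such results stands a conjecture of Palis \cite{Pal}, according to which most systems should be described by their sinks and their SRB measures. Its most basic part asks whether every system can be approximated by one that has at least one sink or one SRB measure.

In the $C^1$ topology the answer is positive for surface diffeomorphisms \cite{Ara} and for three-dimensional flows \cite{Mor}, where one finds sinks, hyperbolic attractors or singular hyperbolic attractors. In higher dimension, Cao, Mi and Yang \cite{CMY} answered the question for diffeomorphisms away from homoclinic tangencies; see also \cite{CYZ,CM}. There a tangency need not produce any sink, as the wild attractor of Turaev and Shilnikov \cite{TS} shows, so that open sets of systems are left out. The proofs of the density conjectures of Smale and Palis announced in \cite{Shi,YY} do not reach these open sets either.

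Another line of work starts from an assumption on Lyapunov exponents. For $C^\infty$ surface diffeomorphisms, a positive exponent on a set of positive area gives an SRB measure \cite{Bur,BCS}. In higher dimension, Ben Ovadia and Burguet \cite{BB} deduce from such an assumption the existence of a measure that is absolutely continuous along disks contained in unstable manifolds. These disks may have too small a dimension for the measure to be SRB. For recent examples without SRB measures, see \cite{Non}.

We answer the question in every dimension, for diffeomorphisms and for vector fields. The only obstruction to an SRB measure on a typical attractor turns out to be the proximity of a sink. This is a statistical counterpart of the dichotomies of Ma\~n\'e \cite{Man} and of Bonatti, D\'iaz and Pujals \cite{BDP} between sinks or sources and weak hyperbolicity, although dominated splittings play no role in the proof.

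\subsection{Settings and the statement of the results}

Let $M$ be a closed manifold of dimension $d\ge2$. We denote by $\varphi_t$ the flow of a vector field $Y$ on $M$, and we put $f=\varphi_1$. A \emph{sink} is a hyperbolic attracting singularity or closed orbit. An \emph{attracting set} is a set $\bigcap_{t\ge0}\varphi_t(U)$, where $U$ is open, non-empty and $\varphi_t(\overline U)\subset U$ for $t>0$. A decreasing intersection of attracting sets is called \emph{quasi-attracting}, and it is a \emph{quasi-attractor} if it is chain transitive. Attractors are quasi-attractors, and every flow has a quasi-attractor.

\begin{definition}
An invariant probability measure is an \emph{SRB measure} if almost every point has a positive Lyapunov exponent and its conditional measures on unstable manifolds are absolutely continuous.
\end{definition}

\begin{definition}
A compact invariant set $\La$ of $Y$ is \emph{$\eps$-far from sinks} if it has a neighborhood that contains no sink of any vector field $Y'$ with $\|Y'-Y\|_{C^1}<\eps$.
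\end{definition}

We use the words \emph{almost every} in the sense of prevalence \cite{HSY}. In Subsection~\ref{ss-random} we define a random $C^\infty$ vector field $Z$ whose law has compact support. A property holds for almost every $Y$ if, for each $C^\infty$ vector field $X$, it holds almost surely for $Y=X+Z$. Such a property holds on a $C^\infty$-dense set.

\begin{theorem}\label{th-main}
There is a constant $c_M>0$ such that almost every $C^\infty$ vector field on $M$ has the following property. For every $\eps>0$, every quasi-attracting set that is $\eps$-far from sinks carries an ergodic SRB measure, of entropy at least $c_M\eps$.
\end{theorem}

The hypothesis holds, for instance, for non-trivial robustly transitive attractors, and for attracting sets with a dominated splitting whose dominating bundle expands volume. Our second theorem has no hypothesis.

\begin{theorem}\label{th-dense}
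Every $C^1$ vector field on $M$ can be $C^1$-approximated
\begin{itemize}
\item either by vector fields with infinitely many sinks,
\item or by $C^\infty$ vector fields each of whose quasi-attractors is a sink or carries an ergodic SRB measure.
\end{itemize}
In particular, the $C^\infty$ vector fields that have a sink or an ergodic SRB measure are $C^1$-dense. The same statements hold for diffeomorphisms.
\end{theorem}

\begin{remark}
Theorem~\ref{th-main} fails for some vector fields. Let $g$ be the time-one map of the figure-eight flow on $S^2$, whose ergodic measures are carried by one saddle and three sources. Let $A$ be a sufficiently hyperbolic toral automorphism. Then $A\times g$ has a strong unstable bundle, so its suspension is far from sinks. But no invariant measure satisfies the entropy formula recalled below.
\end{remark}

\begin{remark}
The theorems concern existence. The measure is physical if its only zero exponent is that of the flow direction \cite{PS}. We do not exclude further zero exponents, and we do not prove the parts of the conjecture of Palis that concern finiteness and basins.
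\end{remark}

\subsection{Entropy and volume growth}\label{ss-entropy}

We embed $M$ in some $\R^D$. Multiplying all vector fields by a constant multiplies $\eps$ and the entropy by that constant. We may thus assume that the vector fields under consideration have $C^1$ norm smaller than a constant that depends only on $M$. In particular $|Y|\le1$, and for $|t|\le100$ the map $\varphi_t$ changes distances and the speed $|Y|$ by a factor at most $1.01$.

We write $B_n(x,\delta)=\{y:\ d(f^kx,f^ky)\le\delta\text{ for }0\le k\le n\}$, and $\|\wedge A\|=\max_{0\le k\le d}\|\wedge^kA\|$ for a linear map $A$. Let $\mu$ be an $f$-invariant probability measure. For $\mu$-almost every $x$, let $h(x)$ be the entropy of the ergodic component of $x$, and let
$$\lambda^+(x)=\lim_{n\to\infty}\frac1n\log\|\wedge Df^n(x)\|$$
be the sum of the positive Lyapunov exponents. Ruelle's inequality says that $h\le\lambda^+$. By Ledrappier and Young \cite{LeY}, $\mu$ is an SRB measure if $h=\lambda^+>0$ almost everywhere. As in \cite{CY,LY}, our measures are obtained through this \emph{entropy formula}.

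The letter $C$ denotes constants that may change from line to line.

\subsection{Plan of the proof}

In Section~\ref{s-curves} we iterate small curves near $\La$. Either they become long often enough to carry a part of an invariant measure, or it is exponentially unlikely that a point of a curve is stretched and also lands in a small target. The technique comes from \cite{Yom,Bur}, and the first alternative is a one-dimensional version of the conclusion of \cite{BB}.

In Section~\ref{s-sink} we show that the second alternative leads to a sink. We cannot choose which return of an orbit the closing lemma will close. We therefore build a pseudo-orbit \emph{none} of whose close returns is expanding.

In Section~\ref{s-srb} we show that for almost every vector field the first alternative gives the entropy formula. As in the work of Tsujii \cite{Tsu}, many independent perturbations are played against an exponential number of configurations. Random perturbations at many scales are also used in \cite{TL}, for a different purpose.

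Appendix~\ref{app} states the classical results that we use.

\section{Curves carry a measure or grow slowly}\label{s-curves}

In this section $Y$ is any $C^\infty$ vector field and $\La$ is a compact invariant set. We fix $\chi\in(0,1/10)$ and put $r=\lceil4(d+3)/\chi\rceil$.

Curves are parametrized by $[0,1]$, and restrictions to subintervals are reparametrized affinely. The \emph{size} of a curve $\gamma$ is $|\gamma|=\sup|\gamma'|$. A non-constant $C^{r+1}$ curve is \emph{bounded} if $\sup|\gamma^{(j)}|\le|\gamma|/10$ for $2\le j\le r+1$. In this case $|\gamma'|\ge0.9|\gamma|$, and the restrictions of $\gamma$ to intervals of length at most $1/2$ are bounded. Given maps $g_1,g_2,\dots$ of $M$, we write $\gamma_k=g_k\circ\dots\circ g_1\circ\gamma$.

\begin{definition}\label{d-exp}
The set $\La$ \emph{carries $\chi$-expanding curves} if there are an $f$-invariant probability measure $\mu$ on $\La$, a $C^r$-compact set $\CC$ of curves, a finite measure $\kappa$ on $\CC$, a non-zero measure $\nu\le\kappa\otimes\Leb$ on $\CC\times[0,1]$, and $C>0$ such that:
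\begin{enumerate}
\item[(C1)] the image $\bar\nu$ of $\nu$ under $(\gamma,u)\mapsto\gamma(u)$ satisfies $\bar\nu\le C\mu$;
\item[(C2)] for $\nu$-almost every $(\gamma,u)$ and every $N\ge0$,
$$\max_{0\le k\le N}|(f^k\circ\gamma)'(u)|\ge C^{-1}e^{\chi N}.$$
\end{enumerate}
\end{definition}

\begin{definition}\label{d-slow}
The set $\La$ has \emph{$\chi$-slow growth} if there are a neighborhood $U$ of $\La$, a $C^{r+1}$-neighborhood $\CN$ of $f$, and constants $C,\delta_0>0$ and $c\in(0,\chi]$ with the following property. Let $\gamma$ be a bounded curve of size at most $\delta_0$, let $g_1,\dots,g_p\in\CN$, let $K\ge1$, and let $\psi:M\to\R$ have $C^{r+1}$ norm at most $1$. Then the set of $u$ such that
$$\gamma_0(u),\dots,\gamma_p(u)\in U,\qquad|\psi\circ\gamma_p(u)|\le K|\gamma|,\qquad|(\psi\circ\gamma_p)'(u)|\ge e^{6\chi p}|\gamma|$$
has Lebesgue measure at most $CKe^{-cp}$.
\end{definition}

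\begin{proposition}\label{p-dich}
The set $\La$ carries $\chi$-expanding curves or has $\chi$-slow growth.
\end{proposition}

\subsection{Subdivision of curves}

Let $\CN_0$ be a bounded $C^{r+1}$-neighborhood of $f$ made of diffeomorphisms $g$ with $\|Dg^{\pm1}\|\le2$.

\begin{lemma}\label{l-cut}
There are $n\ge1$ and $\delta_0\in(0,1)$ with the following property. If $G$ is a composition of $n$ maps of $\CN_0$ and $\gamma$ is a bounded curve of size at most $\delta_0$, then $[0,1]$ can be cut into at most $e^{2\chi n}$ intervals on each of which $G\circ\gamma$ is bounded.
\end{lemma}

\begin{proof}
In this proof $C$ depends only on $r$. The terms of $(G\circ\gamma)^{(r+1)}$ other than $DG\cdot\gamma^{(r+1)}$ are at least quadratic in $|\gamma|$. If $\delta_0$ is small in terms of $n$, then $V=(G\circ\gamma)'/|\gamma|$ satisfies
$$2^{-n-1}\le|V|\le2^n,\qquad|V^{(r)}|\le2^n.$$
Cut $[0,1]$ into at most $C4^{n/r}$ equal intervals, and rescale the variable in each of them to $[0,1]$. By Taylor's formula we can do this so that $V=P+R$, where $P$ is a polynomial of degree less than $r$ and $|R^{(j)}|\le2^{-n}/1000$ for $0\le j\le r$.

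The polynomial $|P|^2$ lies between $4^{-n-2}$ and $4^{n+1}$ on $[0,1]$. Its complex zeros are therefore at distance at least $C^{-1}16^{-n}$ from $[0,1]$. Given $\theta>0$, we can thus cut $[0,1]$ into at most $Cn/\theta$ intervals $J$, each at distance at least $|J|/\theta$ from these zeros. On the real interval of length $|J|/\theta$ with the same center as $J$, the function $|P|$ varies by a factor at most $3^r$. By Markov's inequality, $|J|^j|P^{(j)}|\le C\theta\min_J|P|$ on $J$ for $j\ge1$. If $\theta$ is small in terms of $r$, then $|J|^j|V^{(j)}|\le\frac1{10}\min_J|V|$ for $1\le j\le r$, so that $G\circ\gamma$ is bounded on $J$.

The total number of intervals is at most $Cn4^{n/r}$, which is less than $e^{2\chi n}$ for large $n$.
\end{proof}

Given $\gamma$ and maps $g_k\in\CN_0$, we define nested partitions $\CP_i$ of $[0,1]$ such that $\gamma_{ni}|_I$ is bounded and of size at most $\delta_0$ for all $I\in\CP_i$. The partition $\CP_0$ is trivial. To subdivide $I\in\CP_{i-1}$, we first apply Lemma~\ref{l-cut}. We then cut each resulting interval $J$ into $k=\lceil|\gamma_{ni}|_J|/\delta_0\rceil\le2^n$ equal parts. Let $I_i(u)$ be the element of $\CP_i$ that contains $u$, and let $k_i(u)$ be the corresponding number $k$. If $k_i(u)\ge2$ we say that $I_i(u)$ is \emph{long}; then $\gamma_{ni}|_{I_i(u)}$ has size at least $\delta_0/3$. By induction on $q$,
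\begin{equation}\label{e-count}
\sum_{I\in\CP_q}\frac1{k_1\cdots k_q}\le e^{2\chi nq}.
\end{equation}

\subsection{Proof of Proposition~\ref{p-dich}}

For a neighborhood $U$ of $\La$, consider the set
$$A=\{u:\ \gamma_k(u)\in U\text{ for }0\le k\le nq,\ \ k_1(u)\cdots k_q(u)>e^{2\chi nq}\}.$$

$\bullet$ \emph{First case: there are $U$, $\CN\subset\CN_0$ and $C,c>0$ such that $\Leb(A)\le Ce^{-cq}$ for all $q$, all $\gamma$ and all $g_k\in\CN$.} We prove slow growth. Let $q=\lfloor p/n\rfloor$. We may discard the parameters in $A$. By \eqref{e-count}, the remaining ones lie in at most $e^{4\chi p}$ intervals $I\in\CP_q$.

Let $F$ be the restriction of $\psi\circ\gamma_p$ to such an interval, reparametrized by $[0,1]$. The curve $\gamma_{nq}|_I$ is bounded, of size at most $\min(1,2^p|I||\gamma|)$, so $|F^{(r+1)}|\le C2^p|I||\gamma|$. We must measure the set where $|F|\le K|\gamma|$ and $|F'|\ge H:=e^{6\chi p}|I||\gamma|$. Cut $[0,1]$ into $C2^{p/r}$ intervals on each of which $F'$ is within $H/4$ of a polynomial of degree less than $r$. In each of them, $\{|F'|\ge H\}$ is covered by at most $2r$ intervals on which $|F'|\ge H/2$. Our set thus has measure at most $C2^{p/r}K|\gamma|/H$. Multiplying by $|I|$ and summing over $I$, we get at most $CKe^{4\chi p}2^{p/r}e^{-6\chi p}\le CKe^{-\chi p}$.

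$\bullet$ \emph{Second case.} There is a sequence of data along which $q\to\infty$, the sets $U$ shrink to $\La$, the maps $g_k$ tend to $f$ uniformly in $k$, and $\log\Leb(A)=o(q)$. All limits below are taken along a subsequence of it. Let $P$ be the normalized Lebesgue measure on $A$. The measures $\frac1{nq}\sum_{k=1}^{nq}(\gamma_k)_*P$ converge to an $f$-invariant measure $\mu$ on $\La$.

By the Pliss lemma, each $u\in A$ has at least $\chi q$ \emph{good} indices $i\le q$, for which
$$k_i(u)\cdots k_{i+N}(u)\ge e^{\chi n(N+1)}\qquad\text{for }0\le N\le q-i.$$
For such an index $I_i(u)$ is long. Let $l$ be the last index in $[i,i+N]$ such that $I_l(u)$ is long. Then
\begin{equation}\label{e-pliss}
|I_{i+N}(u)|\le|I_l(u)|\le2^ne^{-\chi nN}|I_i(u)|.
\end{equation}

Let $\CC$ be the $C^r$-closure of the set of bounded curves with size in $[\delta_0/3,\delta_0]$. Choose $u$ with law $P$ and $i$ uniformly in $\{1,\dots,q\}$. Consider the curve $\sigma=\gamma_{ni}|_{I_i(u)}$ and the relative position $\tilde u\in[0,1]$ of $u$ in $I_i(u)$. Let $\kappa$ be the limit of the law of $\sigma$, restricted to the event that $I_i(u)$ is long. Let $\nu$ be the limit of the law of $(\sigma,\tilde u)$, restricted to the event that $i$ is good. Then $\nu$ has mass at least $\chi$, and $\bar\nu\le n\mu$. By \eqref{e-pliss}, the image of $\sigma$ after $n(l-i)\le nN$ steps has derivative at least $2^{-n-2}\delta_0e^{\chi nN}$ at $\tilde u$. For fixed $N$ this passes to the limit, which gives (C2).

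It remains to see that $\nu\le\kappa\otimes\Leb$. The relative entropies
$$H_i=\sum_{I\in\CP_i}P(I)\log\frac{P(I)}{|I|}$$
increase with $i$ and lie between $0$ and $-\log\Leb(A)=o(q)$. For fixed $N$, the average over $i$ of $H_{i+N}-H_i$ thus tends to $0$. By the chain rule and Pinsker's inequality,
$$\frac1q\sum_{i\le q-N}\ \sum_{I\in\CP_i}\ \sum_{J\in\CP_{i+N},\,J\subset I}\Big|P(J)-P(I)\frac{|J|}{|I|}\Big|\longrightarrow0.$$
By \eqref{e-pliss}, good indices only involve intervals $J$ with $|J|/|I|\le2^ne^{-\chi nN}$. Hence, for a continuous function $\Phi\ge0$, the integral $\int\Phi\,d\nu$ exceeds $\int\Phi\,d(\kappa\otimes\Leb)$ by at most the modulus of continuity of $\Phi$ at the scale $2^ne^{-\chi nN}$. We conclude by letting $N\to\infty$. \qed

\section{Slow growth creates a sink}\label{s-sink}

\begin{proposition}\label{p-sink}
There is $c_0>0$, depending only on $M$, with the following property. Let $Y$ be a $C^\infty$ vector field with hyperbolic singularities, and let $\La$ be a quasi-attracting set that is $\eps$-far from sinks. Then $\La$ does not have $\chi$-slow growth for $\chi=c_0\eps$.
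\end{proposition}

Note that $\eps\le\|Y\|_{C^1}$, since arbitrarily small vector fields have a sink in any given open set. We argue by contradiction. Let $U_0$ be a neighborhood of $\La$ that contains no sink of any $\eps$-perturbation. Let $U$ and $c$ be as in Definition~\ref{d-slow}, with $\overline U\subset U_0$. By the \emph{normal cocycle} we mean the action of the derivative on $TM/\R Y$ along a regular orbit.

\subsection{Two elementary perturbations}

The first one is a special case of Franks' lemma. It determines $c_0$.

\begin{lemma}\label{l-franks}
Let $Y'$ be smooth, with $\|Y'-Y\|_{C^1}<\eps/2$. Every closed orbit of $Y'$ in $U_0$, of period $\varpi$, has a multiplier of modulus at least $e^{8\chi\varpi}$.
\end{lemma}

\begin{proof}
Let $\varrho$ be the distance to the orbit. Add to $Y'$ the field $-8\chi\,\zeta(\varrho/R)\nabla(\varrho^2/2)$, where $\zeta$ is a fixed cut-off function equal to $1$ near $0$. For small $R$, its $C^1$ norm is at most $C\chi$ with $C$ depending only on $M$. This is less than $\eps/2$ if $c_0$ is small. The orbit is unchanged, its multipliers are multiplied by $e^{-8\chi\varpi}$, and it cannot become a sink.
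\end{proof}

The second one is the usual \emph{push}. Let $(t,u)$, with $0\le t\le1/2$, be flow box coordinates for a smooth vector field $Y'$, based on a small disk that is almost orthogonal to $Y'$. For $|v|\le R/10$, add to $Y'=\partial_t$ the field $\zeta_1(t)\zeta_2(|u-u_0|/R)\,v$. Here $\zeta_1$ is a bump of integral $1$ supported in $(0,1/2)$, and $\zeta_2$ equals $1$ on $[0,1/2]$ and vanishes beyond $3/4$. Near $u_0$, the new transit map is the translation by $v$. Differentiating in the coordinates of $M$, we see that the $C^1$ norm of the added field is at most
\begin{equation}\label{e-push}
C_M|v|\big(R^{-1}+|Y'(u_0)|^{-1}+\|Y'\|_{C^2}\big),
\end{equation}
where $C_M$ depends only on $M$.

\subsection{Kicked orbits}

The set $\La$ contains the unstable manifolds of its singularities, and none of these is a sink. So it contains a regular point. Choose $\omega>0$ smaller than the speed at this point, and so small that the only full orbits in $\{|Y|\le2\omega\}$ are singularities.

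Fix finitely many flow boxes such that, whenever $|Y(x)|\ge\omega/4$, one of them contains a uniform neighborhood of $\varphi_{[-2,2]}(x)$ in its inner part. Let $b(x)$ be the first such box. For each box $b$ and small $v\in\R^{d-1}$, let $k_{b,v}$ be a diffeomorphism of $M$ that reads $(t,u)\mapsto(t,u+v)$ on the inner part of $b$. We take it smooth in $v$, with $k_{b,0}=\mathrm{id}$.

Given an integer $n\ge100$ and a small $a>0$, we define a random \emph{kicked orbit} $y(t)$, $t\ge0$. It starts at the regular point chosen above and follows the flow, except at integer times $0=t_0<t_1<\cdots$. At time $t_j$ it jumps from its position $x_j$ to $k_{b(x_j),v_j}(x_j)$, where the $v_j$ are independent and uniform in $[-a,a]^{d-1}$. The time $t_{j+1}$ is the first integer time, not smaller than $t_j+n$, at which the speed is at least $\omega$. We record four properties, valid for small $a$.

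\begin{enumerate}
\item[(K1)] The kicked orbit stays in $U$, because $\La$ is quasi-attracting. Almost surely all the $t_j$ are finite. Indeed, otherwise a kick lands on the stable manifold of a singularity in $\overline U$, which meets each transversal in a null set.
\item[(K2)] There is $n_1$, independent of $a$, such that every time $t$ with $|Y(y(t))|\ge\omega/3$ is within $n_1$ of some $t_j$. Indeed, the true orbit of such a point reaches the speed $2\omega$ within a bounded time, in the past or in the future.
\item[(K3)] A kick preserves $Y$ near the point where it acts. So the normal cocycle is defined along a kicked orbit, the derivatives of the kicks being included.
\item[(K4)] Call \emph{pattern} the list of the times and boxes of the kicks in a time interval. If there are $B$ boxes, an interval of length $p$ has at most $(1+nB)^{p/n+1}$ patterns. We fix $n$ so that this is at most $Ce^{cp/2}$.
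\end{enumerate}

\begin{definition}
An \emph{$S$-return} is a pair of times $(t,t')$ with
$$t'-t\ge1,\qquad|Y(y(t))|\ge\omega/2,\qquad d(y(t),y(t'))\le S.$$
Its \emph{length} is $t'-t$. It is \emph{expanding} if the normal cocycle from $t$ to $t'$ has norm at least $e^{7\chi(t'-t)}$.
\end{definition}

\begin{lemma}\label{l-avoid}
Let $K\ge1$. If $p_0$ is large enough and then $a$ is small enough, there are kicked orbits and intervals $[T_0,T]$, containing arbitrarily many kicks, in which every $Ka$-return has length at least $p_0$ and is not expanding.
\end{lemma}

\begin{proof}
Let $\PP_j$ denote the probability given $v_0,\dots,v_{j-1}$. These variables determine $t_j$ and $x_j$.

$\bullet$ \emph{Long returns.} Let $E_{j,p}$ be the event that there is an expanding $Ka$-return $(t,t')$, of length at least $p_0$, with $|t-t_j|\le n_1$ and $\lfloor t'\rfloor=t_j+p$. It is empty unless $p\ge p_1:=p_0-n_1-1$. We claim that
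\begin{equation}\label{e-long}
\PP_j(E_{j,p})\le Ce^{-cp/2},
\end{equation}
where $C$ does not depend on $p_0$ or $a$.

On this event $y(t)$ is within $Ca$ of $\varphi_{t-t_j}(x_j)$. Therefore $y(t_j+p)$ is within $Ca$ of a point of the orbit segment $\varphi_{[-n_1-1,n_1]}(x_j)$ where the speed is at least $\omega/3$. This segment does not depend on $v_j,v_{j+1},\dots$. Cover its part of speed at least $\omega/3$ by a bounded number of arcs, each lying in one flow box. For each arc and each transverse coordinate of its box, let $\psi$ be this coordinate minus its value on the arc, cut off and normalized in $C^{r+1}(M)$.

Fix the pattern on $(t_j,t_j+p]$ and the values of $v_{j+1},v_{j+2},\dots$. When this pattern occurs, $y(t_j+p)$ is the image of $k_{b(x_j),v_j}(x_j)$ under a fixed composition of $p$ maps of the form $f$ or $k_{b,v}\circ f$. These maps belong to $\CN$ for small $a$. The derivative of this image with respect to $v_j$, read in transverse coordinates, is the normal cocycle up to bounded factors. So its norm is at least $C^{-1}e^{7\chi p}$ on $E_{j,p}$. Thus, for one of our functions $\psi$ and one coordinate of $v_j$, the value of $\psi$ at the image is at most $Ca$, and the corresponding partial derivative is at least $C^{-1}e^{7\chi p}$, both in absolute value.

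When this coordinate varies alone, $k_{b(x_j),v_j}(x_j)$ describes a bounded curve of size comparable to $a$. For large $p_0$, slow growth and Fubini's theorem bound the probability by $Ce^{-cp}$. Summing over the patterns gives \eqref{e-long}.

$\bullet$ \emph{Short returns.} Let $m$ be a large integer and $n_2=2n_1+p_0+2$. Let $F_j$ be the event that there is a $Ka$-return $(t,t')$, of length less than $p_0$, with $m\le t-t_j\le m+n_2$. We claim that for small $a$,
\begin{equation}\label{e-short}
\PP_j(F_j)\le C'e^{-7\chi m},
\end{equation}
where $C'$ denotes constants that may depend on $p_0$, but not on $m$ or $a$.

By compactness it is enough to treat a sequence along which $a\to0$ and $x_j\to x\in\overline U$. On bounded time intervals, the kicked orbits then converge uniformly to the orbit of $x$. So $F_j$ is eventually empty unless $x$ is periodic, of period $\varpi\in[1,p_0]$. Take a normal disk $\Sigma$ at $\varphi_\sigma(x)$, where $\sigma\in(0,1)$ and no $\sigma+l\varpi$ is an integer. Let $A$ be the derivative of the return map to $\Sigma$. Let $z_l$ be the crossing of $\Sigma$ by the kicked orbit near the time $t_j+\sigma+l\varpi$. On $F_j$ we have
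$$|z_{l+l'}-z_l|\le C'a$$
for one of at most $C'$ pairs $(l,l')$, where $l'\ge1$ and $l\varpi\ge m-2$.

For a fixed pattern, $z_l$ is a smooth function of $x_j$ and of the kicks. When the later kicks are fixed too, we therefore have $z_l=\mathrm{const}+A^lBv_j+o(a)$, where $B$ is a linear map with uniformly bounded inverse. By Lemma~\ref{l-franks},
$$\|(A^{l'}-I)A^l\|\ge(e^{8\chi}-1)e^{8\chi(m-2)}.$$
So $v_j$ must lie in a slab of width $C'ae^{-8\chi m}+o(a)$. There are at most $C'e^{cm/2}$ patterns and $c\le\chi$, whence \eqref{e-short}.

Put $T_0=m+n_2$. Every return $(t,t')$ of length less than $p_0$ with $t\ge T_0$ is accounted for by some $F_j$. Indeed, for small $a$ the kicked orbit is close to a periodic orbit on $[t-T_0,t]$. So it has speed at least $\omega/3$ somewhere in each subinterval of length $p_0+1$, and (K2) applies.

$\bullet$ \emph{Avoiding all these events.} We use a counting argument in the style of Rosenfeld \cite{Ros}. For $l\ge0$, let $G_{j,l}$ be the event that some $E_{j,p}$ occurs with exactly $l$ kicks in $(t_j,t_j+p]$. For $l=m+n_2+p_0$ we add $F_j$ to it. The event $G_{j,l}$ is determined by $v_0,\dots,v_{j+l}$, and
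$$\PP_j(G_{j,l})\le q_l:=Ce^{-c\max(l,p_1)/2}+C'e^{-7\chi m}\,\mathbf 1_{l=m+n_2+p_0}.$$
Let $\lambda=e^{-c/4}$. Choosing $p_0$ large, then $m$ large, then $a$ small, we obtain $\sum_lq_l\lambda^{-l}\le1-\lambda$.

Let $P_i$ be the probability that no $G_{j,l}$ with $j+l\le i$ occurs, and let $P_{-1}=1$. Conditioning on $v_0,\dots,v_{i-l-1}$ gives
$$P_{i-1}-P_i\le\sum_{l=0}^iq_lP_{i-l-1}.$$
If $P_k\ge\lambda P_{k-1}$ for all $k<i$, the right-hand side is at most $(1-\lambda)P_{i-1}$. By induction, $P_i\ge\lambda P_{i-1}>0$ for all $i$. Together with (K1) and (K2), this proves the lemma.
\end{proof}

\subsection{Proof of Proposition~\ref{p-sink}}

We first fix the constants. For $z$ with $|Y(z)|\ge\omega/2$, take small normal disks $\Sigma_k$ at the points $\varphi_k(z)$, and let $T_k$ be the derivative at $z$ of the holonomy from $\Sigma_0$ to $\Sigma_k$. Apply Lemma~\ref{l-pugh} to these maps, with $\eta=\eps/(100C_M)$. This gives an integer $L$ and a number $\rho$. Shrink $\Sigma_0$ so that, for every $Y_1$ sufficiently $C^1$-close to $Y$ and every $k\le L$, the holonomy $H_k:\Sigma_0\to\Sigma_k$ of $Y_1$ is such that $H_k\circ T_k^{-1}$ is $2$-bi-Lipschitz. By compactness, finitely many $z$ suffice for every point of speed at least $\omega/2$ to flow into the inner half of one of the disks $\Sigma_0$, in a time less than $1/2$ in absolute value. From now on $C$ may depend on these finitely many data. We choose constants $1\ll K_0\ll K$, then $p_0$, then $a$, and take the kicked orbit given by Lemma~\ref{l-avoid}.

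$\bullet$ \emph{Turning the kicks into a vector field.} Say that $(t,t')$ is a \emph{close pair} if it is a $K_0a$-return in $[T_0,T]$ and $|Y(y(t))|\ge0.9\omega$. Since there are arbitrarily many kicks, we may assume that there is a close pair of length less than $T-T_0-100$. Choose a close pair $(t,t')$ whose length is within $1$ of the infimum. Kicks are at least $100$ apart. So there is $\sigma$ with $|\sigma|\le20$ such that $J=[t+\sigma,t'+\sigma]$ lies in $[T_0+1,T-1]$ and has no kick within $3$ of its endpoints. The positions at these endpoints are at distance at most $2K_0a$.

Let $t_j\in J$. By the choice of $(t,t')$, no time in $[t_j,t_j+1]$ belongs to a close pair contained in $J$. Hence the tubes of radius $K_0a/3$ around the arcs $y([t_j,t_j+1/2])$ are disjoint, and $y|_J$ passes only once through each of them. We replace the kick at $t_j$ by a push of vector $v_j$ inside this tube, using the coordinates of the box $b(x_j)$. This gives a smooth vector field $Y_1$ with
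\begin{equation}\label{e-Y1}
\|Y_1-Y\|_{C^1}\le C/K_0,\qquad\|Y_1\|_{C^2}\le C+C/(K_0^2a).
\end{equation}
It has a true orbit $y_1$ that stays within $Ca$ of $y$ on $J$, and coincides with $y$ outside the tubes. Between times spent outside the tubes, the normal cocycles of $y_1$ and $y$ are equal.

$\bullet$ \emph{Closing.} Near the two endpoints of $J$, the orbit $y_1$ crosses one of the disks $\Sigma_0$ at two points $u_0$ and $u_*$, with $|u_0-u_*|\le CK_0a$. Let $u_0,u_1,\dots,u_*$ be all its successive crossings of $\Sigma_0$ between these two. Lemma~\ref{l-pugh} gives crossings $u_i,u_j$, at times $\tau<\tau'$, and points $z_0=u_j,z_1,\dots,z_L=u_i$ in the ball $\Delta=B(u_0,\rho|u_0-u_*|)$.

If $K/K_0$ is large, then $(\tau,\tau')$ is a $Ka$-return of $y$. So it has length at least $p_0$ and it is not expanding. Moreover, the tube swept by $\Delta$ under the flow of $Y_1$ until it reaches $\Sigma_L$ is embedded. Otherwise $y$ would have a $Ka$-return of length at most $L+2<p_0$.

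For each $k<L$ with $z_{k+1}\ne z_k$, perform the push based on $\Sigma_k$ that sends $H_k(z_k)$ to $H_k(z_{k+1})$, with radius $R=|T_k(z_{k+1}-z_k)|/(2\eta)$. Its vector $v$ satisfies $|v|\le4\eta R$ and $|v|\le CK_0a$. By Lemma~\ref{l-pugh}, the supports of these pushes are disjoint, lie in the tube, and miss the passages of $y_1$ that start at the points $u_l$ with $i<l<j$. By \eqref{e-push} and \eqref{e-Y1}, the resulting vector field $Y_2$ satisfies
$$\|Y_2-Y\|_{C^1}\le4C_M\eta+C/K_0+CK_0a<\eps/2.$$

The $Y_2$-orbit of $u_j$ reaches $\Sigma_L$ at $H_L(u_i)$, and then follows $y_1$ back to $u_j$. It is a closed orbit in $U_0$, of period $\varpi\ge\tau'-\tau-C$. Except during a bounded time, its normal cocycle is that of $y$. So its multipliers have modulus at most $Ce^{7\chi(\tau'-\tau)}$. For large $p_0$ this is less than $e^{8\chi\varpi}$, which contradicts Lemma~\ref{l-franks}. \qed

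\section{Expanding curves give an SRB measure}\label{s-srb}

\begin{proposition}\label{p-srb}
Almost every $C^\infty$ vector field has hyperbolic singularities and the following property. For all $\chi$ and all $\mu,\nu$ as in Definition~\ref{d-exp}, we have $h(x)=\lambda^+(x)\ge\chi/2$ for $\bar\nu$-almost every $x$.
\end{proposition}

\subsection{The random vector field}\label{ss-random}

For $w\ge1$ put $s_w=4^{-w}$, and let $M_w$ be a maximal $s_w$-separated subset of $M$. It has $e^{O(w)}$ points. Fix a Borel partition of $M$ into \emph{cells}, one within distance $s_w$ of each $c\in M_w$. Let $\zeta:\R^D\to[0,1]$ be smooth, equal to $1$ on $B(0,2)$ and supported in $B(0,3)$. Let $\Pi_x$ be the orthogonal projection onto $T_xM$. We put
$$Z(x)=\Pi_x\Big(Ax+b+\sum_{w\ge1}e^{-w^{3/2}}\sum_{c\in M_w}\zeta\Big(\frac{x-c}{s_w}\Big)\xi_{w,c}\Big).$$
The affine map $(A,b)$ and the vectors $\xi_{w,c}\in\R^D$ are independent, and each is uniform in a unit ball. The series converges in $C^\infty$, uniformly in these parameters.

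Fix $X$ and let $Y=X+Z$. These vector fields form a $C^\infty$-bounded family, so we can make the change of time unit of Subsection~\ref{ss-entropy} for all of them at once. It multiplies $Z$ by a constant.

The map that sends $(x,A,b)$ to the $1$-jet of $Y$ at $x$ is a submersion. The jets of non-hyperbolic singularities form a finite union of submanifolds of codimension at least $d+1$. So almost surely all singularities are hyperbolic.

We now show that a curve cannot send too much mass into one dynamical ball through many different cells. Fix an integer $r\ge1$ and a rational $\alpha>0$. Let $\delta=\delta(r,\alpha)$ be given by Lemma~\ref{l-yomdin} for our family. For each $w$ we write
$$N=w^2,\qquad s=s_w.$$
Fix a set $\Gamma_N$ of at most $e^{CN}$ curves in $M$, with $C=C(r)$, having the following property for large $N$. If a curve in $M$ is uniformly within $Ne^{-(d+3)N}$ of a polynomial of degree less than $r$, then it is uniformly within $e^{-(d+2)N}$ of a curve of $\Gamma_N$. Such a set is obtained by rounding coefficients and projecting to $M$. Fix also an $e^{-(d+2)N}$-dense set $M^N\subset M$ with at most $e^{CN}$ points.

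A \emph{$q$-test} consists of $\gamma\in\Gamma_N$, $z\in M^N$, integers $1\le t<N$ and $0\le\ell\le dN$, and distinct points $c_1,\dots,c_q\in M_w$. Let $\varphi^0$ be the flow obtained by setting $\xi_{w,c_1},\dots,\xi_{w,c_q}$ to zero. Let $\varphi^i$ be the flow obtained by setting all of these but $\xi_{w,c_i}$ to zero. With $B^0$ denoting dynamical balls for $\varphi^0_1$, define
\begin{align*}
\Theta&=\{x\in B^0_{N-t-1}(z,\delta):\ \|\wedge D\varphi^0_{N-t-1}(x)\|\ge e^\ell\},\\
W_i&=\Leb\{u:\ \varphi^0_t\gamma(u)\in B(c_i,3s/2),\ \ \varphi^i_2\varphi^0_{t-1}\gamma(u)\in\Theta\}.
\end{align*}

\begin{lemma}\label{l-test}
There is $q=q(r,\alpha)$ such that almost surely, for all large $w$, every $q$-test satisfies $\min_iW_i<e^{3\alpha N-\ell}$.
\end{lemma}

\begin{proof}
Fix a test, and condition on all the parameters except $\xi_i=\xi_{w,c_i}$ for $1\le i\le q$. Then $\Theta$ is fixed, and $\Leb(\Theta)\le Ce^{\alpha N-\ell}$ by Lemma~\ref{l-yomdin}. The variable $W_i$ depends only on $\xi_i$.

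Fix $u$ with $\varphi^0_t\gamma(u)\in B(c_i,3s/2)$, and let $x_\sigma=\varphi^i_\sigma\varphi^0_{t-1}\gamma(u)$. Up to the constant of the time change, the derivative of $x_2$ with respect to $\xi_i$ is
$$e^{-w^{3/2}}\int_0^2\zeta\Big(\frac{x_\sigma-c_i}s\Big)\,D\varphi^i_{2-\sigma}(x_\sigma)\,\Pi_{x_\sigma}\,d\sigma.$$
For large $w$ we have $e^{-w^{3/2}}\ll s$. So the scalar factor in the integral equals $1$ during a time at least $s/2$, whatever $\xi_i$ is. Since the vector fields are $C^1$-small, the restriction of $\Pi_{c_i}D\varphi^i_{2-\sigma}\Pi_{x_\sigma}$ to $T_{c_i}M$ is within $1/2$ of the identity. Consequently, on each slice of the unit ball parallel to $T_{c_i}M$, the map $F(\xi_i)=\Pi_{c_i}x_2$ satisfies
$$\langle F(\xi)-F(\xi'),\xi-\xi'\rangle\ge C^{-1}se^{-w^{3/2}}|\xi-\xi'|^2.$$
It is thus injective on the slice, and its inverse is $e^{o(N)}$-Lipschitz. By Fubini's theorem, $x_2\in\Theta$ with probability at most $e^{o(N)}\Leb(\Theta)$. Hence $\EE W_i\le e^{2\alpha N-\ell}$ for large $N$.

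By Markov's inequality and independence, $\min_iW_i\ge e^{3\alpha N-\ell}$ has probability at most $e^{-q\alpha N}$. The number of $q$-tests is at most $e^{CN+O(qw)}$, with $C$ independent of $q$. We take $q>(C+1)/\alpha$ and apply the Borel--Cantelli lemma.
\end{proof}

From now on $Y$ is a vector field with hyperbolic singularities that satisfies the conclusion of Lemma~\ref{l-test} for all $r$ and $\alpha$.

\subsection{Positive entropy prevents close returns}

A test only describes orbits that meet the perturbed balls once. The next lemma provides such orbits. It is a version for flows of the easy half of the theorem of Ornstein and Weiss \cite{OW}. Put
$$R_w=\{x:\ d(\varphi_\tau x,x)\le10s_w\text{ for some }\tau\text{ with }1\le|\tau|\le w^2\}.$$

\begin{lemma}\label{l-return}
For every $f$-invariant probability measure $\mu$, we have $\mu(R_w\cap\{h>0\})\to0$ as $w\to\infty$.
\end{lemma}

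\begin{proof}
By dominated convergence we may assume that $\mu$ is ergodic, with entropy $h>0$. By reversing time, it is enough to treat the part $R$ of $R_w$ defined by $\tau<0$. Suppose that $\mu(R)\ge3\beta>0$ for infinitely many $w$. Let $T=w^4$. The points that visit $R$ at least $2\beta T$ times before time $T$ form a set of measure at least $\beta$.

Let $\theta<\beta h/6$. By \eqref{e-BK} there is $\delta'>0$ such that, for large $T$, one needs at least $e^{(h-\theta)T}$ balls $B_T(\cdot,\delta')$ to cover a set of measure $\beta/2$. Call an \emph{$l$-block} a set whose orbits stay within $\delta'/2$ of each other during the time $[0,l]$. Cover $M$ by a finite number $C_1$ of $1$-blocks, and let $\theta'=\theta/\log(3C_1)$. By \eqref{e-BK} again, for some $l\ge\theta^{-1}\log3$ there is a set $G$ with $\mu(G)>1-\theta'$ that is covered by $e^{(h+\theta)l}$ $l$-blocks. By the ergodic theorem, among the points above there is a set of measure $\beta/2$ whose points spend at most $\theta'T$ of the times before $T$ outside $G$.

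We encode such a point $x$ by cutting $[0,T]$ into intervals from left to right. At the current integer time $t$ we do the following.
\begin{itemize}
\item If $t\ge w^2$ and one of $f^tx,\dots,f^{t+l-1}x$ lies in $R$, we use the \emph{copy interval} $[t,t+w)$ and record the lag $|\tau|$ up to $T^{-2}$.
\item If not, and $f^tx\in G$, we use $[t,t+l)$ and record an $l$-block.
\item Otherwise we use $[t,t+1)$ and record a $1$-block.
\end{itemize}
Every visit to $R$ after time $w^2+l$ lies in a copy interval. So copy intervals cover a length at least $\beta T$. For large $w$ the number of codes is at most
$$3^{T/l+T/w+2}\,(3C_1)^{\theta'T}\,e^{(h+\theta)((1-\beta)T+l)}\,T^{3(T/w+1)}\le e^{((1-\beta)h+4\theta)T}.$$

For $\sigma$ in a copy interval, $\varphi_\sigma x$ is within $10\cdot2^{-w}+T^{-2}$ of the position at time $\sigma$ minus the recorded lag. After at most $T$ such steps back we reach an interval that is not a copy interval, and the accumulated error tends to $0$ with $1/w$. Hence two points with the same code stay $\delta'$-close on $[0,T]$. Since $(1-\beta)h+4\theta<h-\theta$, this is a contradiction.
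\end{proof}

\subsection{Proof of Proposition~\ref{p-srb}}

Let $\mu$, $\nu$, $\chi$ and $r$ be as in Definition~\ref{d-exp}, and note that $2/r\le\chi/10$. Let $\delta=\delta(r,\alpha)$ for some $\alpha$. By Lemma~\ref{l-yomdin}, for large $N$, every $\gamma\in\CC$ and every $z$,
\begin{equation}\label{e-thin}
\begin{split}
\Leb\{u:\ \gamma(u)\in B_N(z,\delta),\ (\gamma,u)\text{ satisfies (C2)}\}\qquad&\\
\le CNe^{(2/r-\chi)N}&\le e^{-3\chi N/4}.
\end{split}
\end{equation}
Thus $\bar\nu(B_N(z,\delta))\le Ce^{-3\chi N/4}$. By \eqref{e-BK} and (C1), all of $\{h<\chi/2\}$ except a set of $\bar\nu$-measure $o(1)$ is covered by $e^{\chi N/2}$ such balls. Hence $h\ge\chi/2$ at $\bar\nu$-almost every point.

Suppose that $h<\lambda^+$ on a set of positive $\bar\nu$-measure. Then there are $h_0,\theta>0$ with $h_0+3\theta\le d$ such that the invariant set
$$\Omega=\{x:\ 0<h(x)\le h_0,\ \ \lambda^+(x)\ge h_0+3\theta\}$$
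has positive $\bar\nu$-measure. Fix a rational $\alpha<\chi\theta/(16d)$, and take the corresponding $\delta$ and $q$. For large $w$ put
$$N=w^2,\qquad m=w\lfloor\chi w/(4d)\rfloor.$$
Call \emph{marked} the multiples of $w$ in $[w,N-m]$. We shall build a $q$-test that contradicts Lemma~\ref{l-test}.

$\bullet$ \emph{Choice of a curve.} Outside a set whose $\mu$-measure tends to $0$, the points $x\in\Omega$ satisfy:
\begin{enumerate}
\item[(i)] $\mu(B_m(f^{N-m}x,\delta/8))\ge e^{-m(h_0+\theta)}$;
\item[(ii)] $\|\wedge Df^{N-t}(f^tx)\|\ge2e^{m(h_0+2\theta)}$ for $0\le t\le N-m+1$;
\item[(iii)] $f^tx\in R_w$ for at most $o(w)$ marked times $t$, where the bound is uniform in $x$.
\end{enumerate}
Here (i) comes from \eqref{e-BK}. Item (ii) follows from the definition of $\lambda^+$, because the left-hand side is at least $\|\wedge Df^N(x)\|/\|\wedge Df^t(x)\|$. Item (iii) follows from Lemma~\ref{l-return} and Markov's inequality.

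By (C1) and $\nu\le\kappa\otimes\Leb$, some curve of $\CC$ has a set of parameters of measure at least $C^{-1}$ that satisfy (i)--(iii) and (C2). Restrict it to a subinterval of length $1/\lceil e^{\chi N/4}\rceil$ in which this set has density at least $C^{-1}$. Denote the restricted curve by $u\mapsto x(u)$, $u\in[0,1]$. Since $r\chi/4\ge d+3$, Taylor's formula shows that it is within $e^{-(d+2)N}$ of some $\gamma\in\Gamma_N$.

By (i), the points $f^{N-m}x(u)$ given by our parameters are covered by $e^{m(h_0+\theta)}$ balls $B_m(\cdot,\delta/4)$. Keeping one ball, we get a set $A$ of parameters, of measure at least $C^{-1}e^{-m(h_0+\theta)}$, whose orbits are within $\delta/2$ of each other at the integer times of $[N-m,N]$.

$\bullet$ \emph{Choice of a time.} A \emph{tube} is the $5s$-neighborhood of an orbit segment of duration $\delta/10$. For large $w$, two points of a tube, or of a cell, stay within $\delta/2$ of each other for $w$ backward iterates. We go through the marked times $t$ in decreasing order, and reduce $A$ as follows.
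\begin{enumerate}
\item[(a)] Suppose that $f^tx(u)\in R_w$ for at least half of $A$. We keep these parameters, and among them those for which $f^tx(u)$ lies in the most charged cell. The measure is divided by at most $e^{O(w)}$.
\item[(b)] Otherwise we discard the parameters with $f^tx(u)\in R_w$. If some tube contains $f^tx(u)$ for a proportion at least $N^{-2}$ of those that remain, we keep these. The measure is divided by at most $2N^2$.
\item[(c)] If there is no such tube, we stop.
\end{enumerate}
When we arrive at $t$, the orbits given by $A$ are within $\delta/2$ of each other at the integer times of $[t,N]$. By (iii), case (a) occurs $o(w)$ times. So at every stage
\begin{equation}\label{e-mass}
\Leb(A)\ge e^{-m(h_0+\theta)-o(N)}\ge e^{-\chi N/4-o(N)}.
\end{equation}
If we never stopped, the final set would be mapped by $x(\cdot)$ into one ball $B_N(\cdot,\delta)$. By \eqref{e-thin} and the length of our subinterval, it would have measure at most $2e^{-\chi N/2}$. This contradicts \eqref{e-mass}, so we stop at some marked time $t$.

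$\bullet$ \emph{Choice of the cells.} Pick $u_1,\dots,u_q$ independently and uniformly in $A$. Let $c_i\in M_w$ be the center of the cell that contains $f^tx(u_i)$, and let $A_i$ be the set of $u\in A$ with $f^tx(u)$ in this cell. The probability that $\Leb(A_i)\le\Leb(A)/(N\#M_w)$ is at most $1/N$.

The $5s$-neighborhood of $\varphi_{[0,N]}(x(u_i))$ is covered by $CN$ tubes. By (c), for $j\ne i$ this orbit segment meets $B(c_j,4s)$ with probability at most $C/N$. Given $c_1,\dots,c_q$, the parameter $u_i$ is uniform in $A_i$. So for large $N$ there is a choice of $c_1,\dots,c_q$, necessarily distinct, and of subsets $A_i'\subset A_i$, such that
$$\Leb(A_i')\ge\tfrac12\Leb(A_i)\ge e^{-m(h_0+\theta)-o(N)}$$
and the orbit segments given by $A_i'$ avoid $B(c_j,4s)$ for all $j\ne i$. Since $f^tx(u)\notin R_w$, these segments meet $B(c_i,4s)$ only at times in $(t-1,t+1)$.

$\bullet$ \emph{The test.} Take $\gamma$, $t$ and the $c_i$ as above. Put $\ell=\lfloor m(h_0+2\theta)\rfloor$, and let $z\in M^N$ be a point closest to $f^{t+1}x(u)$ for some $u\in A'_1$. For $u\in A_i'$, the orbit of $x(u)$ follows $\varphi^0$ on $[0,t-1]$, then $\varphi^i$ on $[t-1,t+1]$, and then $\varphi^0$ again on $[t+1,N]$. Also $\varphi^0_tx(u)$ is within $s+o(s)$ of $c_i$.

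Now replace $x(u)$ by $\gamma(u)$. The initial error is at most $e^{-(d+2)N}$. Along these flows, it changes positions and the norms $\|\wedge D\varphi^0_{N-t-1}\|$ by at most $C2^{(d+2)N}e^{-(d+2)N}=o(s)$. By (ii), and because the orbits given by $A$ are $\delta/2$-close after time $t$, every $u\in A_i'$ is counted in $W_i$. Therefore
$$W_i\,e^{\ell}\ge e^{m\theta-o(N)}\ge e^{3\alpha N}\qquad(1\le i\le q)$$
for all large $w$. This contradicts Lemma~\ref{l-test}. \qed

\subsection{Proof of the theorems}

\begin{proof}[Proof of Theorem~\ref{th-main}]
Let $Y$ satisfy the conclusion of Proposition~\ref{p-srb}. Let $\La$ be quasi-attracting and $\eps$-far from sinks, and put $\chi=c_0\eps$. By Propositions~\ref{p-sink} and~\ref{p-dich}, $\La$ carries $\chi$-expanding curves. By Proposition~\ref{p-srb} and (C1), we have $h=\lambda^+\ge\chi/2$ on a set of positive $\mu$-measure. So some $f$-ergodic measure $\mu'$ on $\La$ satisfies the entropy formula and has entropy at least $\chi/2$. The measure $\int_0^1(\varphi_t)_*\mu'\,dt$ is invariant and ergodic for the flow, and has the same entropy and exponents. It is an SRB measure by \cite{LeY}. We take $c_M=c_0/2$.
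\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-dense}]
Let $\mathcal U$ be a non-empty $C^1$-open set of vector fields. For each $k$, having at least $k$ sinks is an open property. If all these properties are dense in $\mathcal U$, then by Baire's theorem some element of $\mathcal U$ has infinitely many sinks. Otherwise the number of sinks is bounded on a non-empty open subset of $\mathcal U$. It is then constant on the open set $\mathcal V$ where it reaches its maximum, and in $\mathcal V$ all sinks vary continuously.

Choose a $C^\infty$ vector field in $\mathcal V$ that satisfies Theorem~\ref{th-main}. A quasi-attractor that is not a sink is disjoint from the finitely many sinks. So it is $\eps$-far from sinks for some $\eps>0$, and it carries an ergodic SRB measure. The density statement follows, because quasi-attractors exist and a sink persists under smoothing.

For diffeomorphisms, define $\mathcal V$ in the same way, and suspend a smooth element of $\mathcal V$. Approximate the suspension by a $C^\infty$ vector field $Y$ that satisfies Theorem~\ref{th-main}. Its return map $g$ to the global section is smooth and lies in $\mathcal V$, and vector fields close to $Y$ have return maps close to $g$. A quasi-attractor of $g$ that is not a sink therefore generates a quasi-attracting set of $Y$ that is far from sinks. This set carries an ergodic SRB measure, which induces an ergodic measure for $g$. By Abramov's formula, the entropy and the non-zero exponents are all multiplied by the mean return time. So the induced measure satisfies the entropy formula with positive entropy, and it is an SRB measure.
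\end{proof}

\appendix
\section{Classical results}\label{app}

\subsection{Local entropy}

The theorem of Brin and Katok \cite{BK} states that for an $f$-invariant probability measure $\mu$ and $\mu$-almost every $x$,
\begin{equation}\label{e-BK}
h(x)=\sup_{\delta>0}\liminf_{n\to\infty}\frac{-\log\mu(B_n(x,\delta))}n=\sup_{\delta>0}\limsup_{n\to\infty}\frac{-\log\mu(B_n(x,\delta))}n.
\end{equation}
We use it together with the following observation. A set of points $x$ with $\mu(B_n(x,\delta/2))\ge\beta$ is covered by at most $1/\beta$ balls $B_n(\cdot,\delta)$, as one sees by taking a maximal separated subset.

\subsection{Local volume growth}

Consider a $C^\infty$-bounded family of maps $f$ with $\|Df\|\le2$, and a $C^r$-bounded family of maps $\sigma:[0,1]^k\to M$, where $k\ge1$. Yomdin's theorem \cite{Yom,Gro} gives $\delta>0$, depending only on the first family and on $r$, and $C>0$, such that
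$$\int_{\sigma^{-1}B_n(z,\delta)}\|\wedge^kD(f^n\circ\sigma)\|\le Ce^{2kn/r}\qquad\text{for all }z\text{ and }n.$$

\begin{lemma}\label{l-yomdin}
Given such a family of maps $f$, an integer $r\ge1$ and $\alpha>0$, there is $\delta>0$ such that, for all $z$ and $n$,
$$\int_{\gamma^{-1}B_n(z,\delta)}|(f^n\circ\gamma)'|\le Ce^{2n/r},\qquad\int_{B_n(z,\delta)}\|\wedge Df^n\|\,d\Leb\le Ce^{\alpha n}.$$
Here $\gamma$ ranges over any $C^r$-bounded set of curves, on which $C$ may depend.
\end{lemma}

\begin{proof}
The first bound is the case $k=1$. For the second we follow Kozlovski \cite{Koz}. In a chart, $\|\wedge^kDf^n\|$ is at most a constant times the sum of the Jacobians of $f^n$ along the coordinate $k$-planes. We apply Yomdin's theorem to these planes, with an order of smoothness at least $2d/\alpha$, and use Fubini's theorem.
\end{proof}

\subsection{The linear part of the closing lemma}

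The following statement is the algebraic core of Pugh's closing lemma \cite{Pug,PR}, in the form given by Mai \cite{Mai}; see also \cite{Wen}.

\begin{lemma}\label{l-pugh}
Let $T_k:E\to E_k$, $k\ge0$, be linear isomorphisms between Euclidean spaces, and let $\eta>0$. There are an integer $L$ and a number $\rho>1$ with the following property. Let $u_0,\dots,u_m$ be points of $E$, with $m\ge1$, and let $\Delta$ be the closed ball of center $u_0$ and radius $\rho|u_0-u_m|$. Then there are $i<j$ and points $z_0=u_j,z_1,\dots,z_L=u_i$ of $\Delta$ such that, for each $k<L$, the open ball of center $T_kz_k$ and radius $\eta^{-1}|T_k(z_{k+1}-z_k)|$ is contained in $T_k\Delta$ and contains no point $T_ku_l$ with $i<l<j$.
\end{lemma}

\end{document}
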